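\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\z}{\boldsymbol z}
\newcommand{\f}{\boldsymbol f}
\newcommand{\y}{\boldsymbol y}
\newcommand{\X}{\boldsymbol X}
\newcommand{\G}{\boldsymbol G}
\newcommand{\U}{\boldsymbol U}
\newcommand{\bP}{\boldsymbol P}
\newcommand{\p}{\boldsymbol p}
\newcommand{\bt}{\boldsymbol t}
\newcommand{\s}{\boldsymbol s}
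\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bzeta}{\boldsymbol\zeta}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\tr}{tr}

\title[$G$-functions in several variables]{$G$-functions in several variables:\\ lifting algebraic relations between values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend to several variables the theorem of Bombieri and Andr\'e on the values of $G$-functions. Consider an algebraic point of bounded degree whose distance to the origin is at most a negative power of its height. We show that every algebraic relation of bounded degree between the values at this point, over a number field of bounded degree, is the specialization of a functional relation that holds along one of finitely many subvarieties. The height of the relation is not restricted. We also obtain a version for relations that hold at several places of an arbitrary number field, with bounds that are polynomial in the degree of the relation, and an independence theorem for points of very different heights.

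As an application, for every $k$, the numbers $1$, $\Li_j(1/a)$, $\Li_j(1/b)$, $1\le j\le k$, are linearly independent over $\Q$ for all sufficiently large distinct integers $a$ and $b$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An identity between analytic functions gives an identity between numbers wherever the functions can be evaluated. A basic question in transcendence theory is whether all relations between the values arise in this way. For Siegel's $G$-functions, which include the polylogarithms and the elliptic integrals, the answer is negative in general, as complex multiplication shows. Siegel \cite{Si} suggested that it becomes positive for relations of bounded degree at rational points very close to the origin.

For functions of one variable, this has been known since the 1980s. However, several variables appear as soon as one considers the periods of a family with several parameters, or simply the values of a single function at two unrelated points. The aim of this paper is to prove the corresponding result in any number of variables.

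\subsection{Differential systems and $G$-functions}

Let $\K_0\subset\C$ be a number field, $\z=(z_1,\ldots,z_n)$, and $\partial_i=\partial/\partial z_i$. We consider systems
\begin{equation}\label{eq:system}
\partial_i\y=A_i(\z)\y,\qquad 1\le i\le n,
\end{equation}
where the $m\times m$ matrices $q_0A_i$ have entries in $\K_0[\z]$ for some non-zero $q_0\in\K_0[\z]$. They are always assumed to be integrable, that is, $\partial_iA_j+A_jA_i=\partial_jA_i+A_iA_j$. A point $\bxi$ is \emph{regular} if $q_0(\bxi)\neq0$. For $\gamma\in\N^n$, repeated differentiation of \eqref{eq:system} gives a matrix $A^{[\gamma]}$ such that $\partial^\gamma\y/\gamma!=A^{[\gamma]}\y$. The entries of $q_0^{|\gamma|}A^{[\gamma]}$ are polynomials of degree $O(|\gamma|)$.

We write $h$ for the absolute logarithmic affine height of a finite family of algebraic numbers, and $H=e^h$. The height of a family of polynomials is that of the family of all their coefficients. The part of total degree at most $N$ of a power series $\phi$ is denoted by $[\phi]_N$.

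\begin{defi}
A solution $\f\in\K_0[[\z]]^m$ of \eqref{eq:system}, with coordinates $f_1,\ldots,f_m$, is a \emph{$G$-vector} if
\begin{itemize}
\item[(a)] $h([\f]_N)=O(N)$, and
\item[(b)] the family $(q_0^{|\gamma|}A^{[\gamma]})_{|\gamma|\le N}$ has height $O(N)$.
\end{itemize}
\end{defi}

Condition (a) says that the $f_i$ are $G$-functions, and (b) is Galochkin's condition \cite{Ga}. If $n=1$ and the $f_i$ are linearly independent over $\Qb(z)$, then (a) implies (b), by a theorem of D.~and G.~Chudnovsky \cite{CC}. Di Vizio \cite{DV} extended their theorem to several variables. Concatenations and Kronecker products of $G$-vectors in separate variables are again $G$-vectors.

\subsection{Previous results}

\subsubsection{The case $n=1$}
After the work of Galochkin \cite{Ga}, Bombieri \cite{Bo} proved a general inequality for relations between values of $G$-functions that hold at several places; see also D\`ebes \cite{De}. In the form given by Andr\'e \cite{An}, it says that the points at which there is a non-trivial global relation of degree $D$ have logarithmic height bounded by a power of $D+1$. This statement is the Diophantine input of the $G$-function method for unlikely intersections on curves; see \cite{An,DO}.

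\subsubsection{The case $n\ge2$}
The differential theory of $G$-functions in several variables is well developed \cite{AB,DV}, but to our knowledge Bombieri's theorem has no counterpart there. Siegel's method meets two obstacles. A linear combination of $r$ series with polynomial coefficients of degree $L$ can only be made to vanish to order about $r^{1/n}L$, instead of $rL$. Furthermore, the order of a determinant at the origin no longer controls its order at the point $\bxi$ under study. Restricting to the line through $\bxi$ does not help, since the constants in (a) and (b) then grow like $h(\bxi)$. The algebraicity criteria of Corvaja and Zannier \cite{CZ} and Xie \cite{Xie} apply to general analytic functions, but they can only reach relations of height $O(h(\bxi))$.

The polylogarithms $\Li_j(z)=\sum_{l\ge1}z^l/l^j$ illustrate the situation. Their linear independence at one point $1/a$, with $a$ large, goes back to Niki\v sin \cite{Ni}. David, Hirata-Kohno and Kawashima \cite{DHK} treat several points $\alpha_1/\beta,\ldots,\alpha_n/\beta$, with $\beta$ large compared with the height of the $\alpha_i$. For $1/a$ and $1/b$, this requires a very large common divisor of $a$ and $b$. Calegari, Dimitrov and Tang \cite{CDT} proved that $1$, $\log(1+1/a)$, $\log(1+1/b)$ and the product of these two logarithms are linearly independent when $0<|a/b-1|<10^{-6}$.

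A proof of Schanuel's conjecture, which covers all relations between logarithms, was announced by OpenAI in December 2026 (see \cite[Section 3]{La}). We use neither this result nor any form of the period conjecture. The latter predicts that a relation between periods has a geometric explanation at the point where it occurs. It does not say that the relation persists when the point moves.

\section{Main results}

Set $\X=(X_1,\ldots,X_m)$. Let $\bxi\in\Qb^n$ be a point near which $\f$ converges, and let $P\in\Qb[\X]$ be a form of degree $D$. Let $W\subset\mathbb A^n$ be an irreducible subvariety defined over $\Qb$. We say that $P$ \emph{lifts along $W$} at $\bxi$ if $\bxi$ is a smooth point of $W$ and there is a form $Q(\z,\X)$ of degree $D$ in $\X$ such that
$$
Q(\z,\f(\z))=0\ \text{ on $W$ near $\bxi$}\qquad\text{and}\qquad Q(\bxi,\X)=P(\X).
$$
Here, the coefficients of $Q$ are required to be holomorphic on $W$ near $\bxi$ and algebraic over $\Qb(W)$.

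\begin{thm}[Lifting]\label{thm:lifting}
Let $\f$ be a $G$-vector, let $d$ and $D$ be positive integers, and let $\delta>0$. There exist $\varepsilon>0$ and finitely many irreducible subvarieties $W_1,\ldots,W_l$ of $\mathbb A^n$, defined over $\Qb$ and containing the origin, with the following property. Let $\K\subset\C$ be a number field of degree at most $d$, and let $\bxi\in\K^n$ be a regular point such that
\begin{equation}\label{eq:small}
0<\|\bxi\|\le\min\{\varepsilon,H(\bxi)^{-\delta}\}.
\end{equation}
Then every form $P\in\K[\X]$ of degree $D$ such that $P(\f(\bxi))=0$ lifts along one of the $W_i$ at $\bxi$.
\end{thm}

Neither $\varepsilon$ nor the $W_i$ depend on the coefficients of $P$. Inhomogeneous relations are covered by adjoining the constant function $1$ to $\f$.

\begin{coro}\label{cor:generic}
Assume moreover that $f_1,\ldots,f_p$ are algebraically independent over $\Qb(\z)$, where $p\le m$. Then there are $\varepsilon>0$ and a hypersurface such that, for all $\K$ and $\bxi$ as above with $\bxi$ outside this hypersurface, $f_1(\bxi),\ldots,f_p(\bxi)$ satisfy no non-trivial algebraic relation of degree at most $D$ over $\K$.
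\end{coro}

\begin{rem}
Proper subvarieties cannot be avoided. Let $a,b$ be coprime positive integers, and let $u=1+1/k$, with $k$ a large integer. The functions $\log(1+z_1)$ and $\log(1+z_2)$ take linearly dependent values at $(u^a-1,u^b-1)$. Hence the curve $(1+z_1)^b=(1+z_2)^a$ must occur among the $W_i$ when $\delta<1/\max\{a,b\}$. This also shows that one cannot take $\delta=0$. The rational values of $\sqrt{1+z}$ at $u^2-1$ show that algebraic coefficients must be allowed in $Q$.
\end{rem}

Our second result concerns number fields of any degree. If $v$ is a place of a number field $\K\supset\K_0$, let $R_v$ be the largest number in $(0,1]$ such that $\f$ converges $v$-adically for $\|\z\|_v<R_v$. Given $\bxi\in\K^n\setminus\{0\}$, a finite set $V$ of places of $\K$ is \emph{admissible} for $\bxi$ if $\|\bxi\|_v<R_v$ for all $v\in V$. We then set
$$
\lambda_V(\bxi):=\sum_{v\in V}d_v\log\frac{R_v}{\|\bxi\|_v},\qquad\text{where }\ d_v:=\frac{[\K_v:\Q_v]}{[\K:\Q]}.
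$$

\begin{thm}[Global relations]\label{thm:global}
Let $\f$ be a $G$-vector such that $\Qb(\z)$ is algebraically closed in $\Qb(\z,\f)$. There is a number $c$, depending only on $\f$ and its system, with the following property. Let $\K\supset\K_0$ be a number field, $\bxi\in\K^n\setminus\{0\}$, $0<\delta\le1$, and let $V$ be an admissible set such that $\lambda_V(\bxi)\ge\delta h(\bxi)$. Let $P\in\K[\X]$ be a form of degree $D\ge1$ such that $P(\f(\bxi))=0$ in $\K_v$ for every $v\in V$. Then one of the following holds.
\begin{itemize}
\item[(i)] There is $Q\in\K[\z,\X]$, homogeneous of degree $D$ in $\X$, such that $Q(\z,\f(\z))=0$ and $Q(\bxi,\X)=P(\X)$.
\item[(ii)] The point $\bxi$ is a zero of a non-zero polynomial of $\K[\z]$ whose degree and logarithmic height are at most $(2D/\delta)^c$.
\end{itemize}
\end{thm}

When $n=1$, (ii) is a polynomial bound for $h(\bxi)$, as in the theorem of Bombieri and Andr\'e. When $n\ge2$, the condition on $\lambda_V$ is a real restriction even if $V$ is taken as large as possible, because the origin is no longer a divisor.

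Condition \eqref{eq:small} forces the non-zero coordinates of $\bxi$ to have comparable logarithmic heights. For functions of separate variables, we can also treat the opposite situation, and no exceptional subvariety occurs.

\begin{thm}[Separated heights]\label{thm:separated}
For $1\le i\le n$, let $\f_i$ be a $G$-vector in one variable whose coordinates $f_{i,1},\ldots,f_{i,m_i}$ are linearly independent over the algebraic closure of $\C(z)$. Given $d\ge1$ and $\delta>0$, there is a number $C_0$ with the following property. Let $\xi_1,\ldots,\xi_n$ belong to a number field $\K\subset\C$ of degree at most $d$, and assume that
$$
|\xi_i|\le H(\xi_i)^{-\delta}\quad(i\le n),\qquad h(\xi_1)\ge C_0,\qquad h(\xi_{i+1})\ge C_0h(\xi_i)\quad(i<n).
$$
Then the $m_1\cdots m_n$ products $f_{1,j_1}(\xi_1)\cdots f_{n,j_n}(\xi_n)$ are linearly independent over $\K$.
\end{thm}

For two points, Theorems \ref{thm:lifting} and \ref{thm:separated} together cover all relative sizes. For three points or more, we do not treat the mixed case where some heights are comparable and others are not.

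\begin{coro}\label{cor:polylog}
Let $k$ be a positive integer.
\begin{itemize}
\item[(i)] Given $n$, $d$ and $\delta>0$, there is $\varepsilon>0$ with the following property. Let $[\K:\Q]\le d$ and let $\bxi\in(\K^\star)^n$ satisfy \eqref{eq:small}. If $1-\xi_1,\ldots,1-\xi_n$ are multiplicatively independent, then $1$ and the numbers $\Li_j(\xi_i)$, $1\le i\le n$, $1\le j\le k$, are linearly independent over $\K$.
\item[(ii)] There is $a_0$ such that, for all integers $b>a\ge a_0$, the numbers $1$, $\Li_j(1/a)$, $\Li_j(1/b)$, $1\le j\le k$, are linearly independent over $\Q$.
\end{itemize}
\end{coro}

In the proof, the differential system transports the relation $P$ to nearby points, and the auxiliary function is built modulo all algebraic relations between the transported coefficients. This device is due, for difference equations, to Loxton and van der Poorten \cite{LvdP} and to Adamczewski and Faverjon \cite{AF1,AF2}. The count of dimensions is close to the one in Chudnovsky's graded Pad\'e approximations \cite{Ch}. A determinant of Shidlovskii's type \cite{Sh} then gives a polynomial of large multiplicity at $\bxi$. Its degree does not rule this out, but its height is small, and this confines $\bxi$ to a hypersurface.

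This last step is carried out in Section \ref{sec:vanishing}. In Section \ref{sec:charts} we state a result on an arbitrary variety, Theorem \ref{thm:chart}, which we prove in Section \ref{sec:proof}. The results above are deduced in Section \ref{sec:final}.

\subsubsection*{Notation}
The absolute values $|\cdot|_v$ extend the usual ones on $\Q$, and $\|\cdot\|$, $\|\cdot\|_v$ denote maximum norms, so that $h=\sum_vd_v\log^+\|\cdot\|_v$. Let $\bt=(t_1,\ldots,t_e)$ be indeterminates. Elements of a field $\mathbb L\supset\Q(\bt)$ are \emph{strongly independent} if they are linearly independent over $\overline{\Q(\bt)}$ in $\overline{\mathbb L}$. It is enough to check this over the algebraic closure of $\Q(\bt)$ in $\mathbb L$, since $\mathbb L$ is a regular extension of that field.

\section{A vanishing theorem}\label{sec:vanishing}

Let $\K$ be a number field and let $Q\in\K[t_1,\ldots,t_e]$ be non-zero. Let $M_v(Q)$ denote its Mahler measure if $v$ is Archimedean, and $\|Q\|_v$ otherwise. Set
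$$
\size(Q):=\deg Q+\sum_vd_v\log M_v(Q).
$$
The size of a product is the sum of the sizes, and $\size(Q)\ge\deg Q$. If $v$ is Archimedean and $\ell_v(Q)$ is the sum of the absolute values of the coefficients, then
\begin{equation}\label{eq:mahler}
M_v(Q)\le\ell_v(Q)\le2^{e\deg Q}M_v(Q);
\end{equation}
see \cite[Section 1.6]{BG}. Hence $\size(Q)\le h(Q)+(e+1)\deg Q$, and $h(Q)\le e\size(Q)$ if some coefficient of $Q$ equals $1$.

The following statement is of the same nature as the one-factor case of Faltings' product theorem \cite{Fa}. We give a direct proof.

\begin{thm}\label{thm:vanishing}
Let $\boldsymbol a\in\K^e$ and $\varkappa\ge1$. Assume that some non-constant $Q\in\K[\bt]$ satisfies $\size(Q)\le\varkappa\ord_{\boldsymbol a}Q$. Then $\boldsymbol a$ is a zero of a non-zero polynomial of $\K[\bt]$ of size at most $(16(e+2)\varkappa)^{2^e}$.
\end{thm}

\begin{proof}
Both sides of the assumed inequality are additive, so we may take $Q$ irreducible. Set $\mu=\ord_{\boldsymbol a}Q\ge1$. If $\mu=1$, then $Q$ has size at most $\varkappa$ and we are done. This always happens when $e=1$.

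Assume that $\mu\ge2$. After renumbering, $Q$ has degree $k\ge1$ in $t_e$. The resultant $Q_1$ of $Q$ and $\partial Q/\partial t_e$ with respect to $t_e$ is a non-zero polynomial in $t_1,\ldots,t_{e-1}$. The Sylvester determinant gives $\deg Q_1\le2k\deg Q$. It also gives $\|Q_1\|_v\le\|Q\|_v^{2k-1}$ at finite places, and $\ell_v(Q_1)\le k^k\ell_v(Q)^{2k-1}$ at the others. By \eqref{eq:mahler},
$$
\size(Q_1)\le2k(e+2)\size(Q)\le2(e+2)\varkappa k\mu.
$$

Now write the Sylvester matrix in the basis $(t_e-a_e)^i$, $0\le i\le2k-2$. Its rows represent polynomials of order at least $\mu-1$ at $\boldsymbol a$. The entries of column $i$ therefore have order at least $\mu-1-i$ at $\boldsymbol a'=(a_1,\ldots,a_{e-1})$. Since $\mu-1\ge\mu/2$ and $k\le\varkappa\mu$, we get
$$
\ord_{\boldsymbol a'}Q_1\ge\frac{\mu-1}{2}\min\{k,\mu-1\}\ge\frac{k\mu}{8\varkappa}.
$$
Thus $Q_1$ satisfies the assumption at $\boldsymbol a'$, with $16(e+2)\varkappa^2$ in place of $\varkappa$. The result follows by induction on $e$.
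\end{proof}

\section{Relations along a variety}\label{sec:charts}

We fix a $G$-vector $\f$. Theorem \ref{thm:lifting} is proved by descending induction on subvarieties, and so we need to work on a variety that maps to $\mathbb A^n$.

\subsection{Charts}

\begin{defi}
Let $e\ge1$, let $q\in\K_0[\bt]$ be non-zero, and let $\chi\in\K_0[\bt][T]$ be monic of degree $b$. Assume that $\chi$ is irreducible over $\Qb(\bt)$ and that its discriminant divides a power of $q$. A \emph{chart} consists of the ring
$$
\cO:=\K_0[\bt,1/q][T]/(\chi)
$$
and of a tuple $\bzeta\in\cO^n$ such that $q_0(\bzeta)$ is invertible in $\cO$.
\end{defi}

The class of $T$ is denoted by $\theta$. The derivations $\partial/\partial t_i$ extend to $\cO$. For a number field $\K\supset\K_0$, the ring $\cO_\K:=\cO\otimes_{\K_0}\K$ is a domain. A \emph{$\K$-point} $x$ is a morphism of $\K_0$-algebras $\cO\to\K$, written $u\mapsto u(x)$. By Hensel's lemma, the substitution $\bt=\bt(x)+\s$ extends to an embedding of $\cO_\K$ into $\K[[\s]]$ under which $u(x)$ is the constant term of $u$. We identify $\cO_\K$ with its image.

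Set $\bxi=\bzeta(x)$. If $\|\bxi\|_v<R_v$, we let $\f_v\in\K_v[[\s]]^m$ denote the result of substituting $\bzeta$ into the $v$-adic Taylor series of $\f$ at $\bxi$.

\subsection{The general statement}

\begin{thm}\label{thm:chart}
Given $\f$ and a chart, there is a number $c$ with the following property. Let $x$ be a $\K$-point such that $\bxi=\bzeta(x)\ne0$, let $V$ be admissible for $\bxi$, let $P\in\K[\X]$ be a form of degree $D\ge1$, and let $0<\delta\le1$. Assume that the following conditions hold.
\begin{itemize}
\item[(A)] $\lambda_V(\bxi)\ge\delta h(\bt(x))$.
\item[(B)] $P(\f(\bxi))=0$ in $\K_v$ for every $v\in V$.
\item[(C)] There are a set $\cB\subset\{\mu\in\N^m:|\mu|=D\}$ and elements $a_{\nu\mu}\in\cO_\K$ such that, for every $v\in V$, the series $\f_v^\mu$, $\mu\in\cB$, are strongly independent, and $\f_v^\nu=\sum_{\mu\in\cB}a_{\nu\mu}\f_v^\mu$ whenever $|\nu|=D$.
\end{itemize}
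Then one of the following holds.
\begin{itemize}
\item[(i)] There is a form $Q\in\cO_\K[\X]$ of degree $D$ that specializes to $P$ at $x$ and satisfies $Q(\f_v)=0$ for every $v\in V$.
\item[(ii)] The point $\bt(x)$ is a zero of a non-zero polynomial of $\K[\bt]$ of size at most $(2D/\delta)^c$.
\end{itemize}
\end{thm}

\section{Proof of Theorem \ref{thm:chart}}\label{sec:proof}

In this section, $c,c_1$ denote positive numbers that depend only on $\f$, its system, and the chart, while $C,C_1$ denote positive numbers bounded by $(2D/\delta)^c$. The values of $c$ and $C$ may change from line to line. The symbols $O$ and $o$ refer to an integer parameter $N$ or $L$, and they may depend on all the other data, including $\K$, $x$, $V$, and $P$. Since $L$ will tend to infinity, the coefficients of $P$ will only affect negligible terms.

Set $\hh=1+h(\bt(x))$. The polynomial $t_1-t_1(x)$ has size at most $\hh$, so that (ii) holds whenever $\hh\le C$. In particular, we may assume by (A) that $V$ is not empty.

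\subsection{Taylor coefficients}

Each fixed $u\in\cO$ is integral over $\K_0[\bt,1/q]$, so $h(u(x))$ is at most $\hh$ times a number depending only on $u$ and the chart. In particular, $h(\bxi)\le c\hh$. Set
$$
Y:=\sum_{\gamma\in\N^n}A^{[\gamma]}(\bxi)(\bzeta-\bxi)^\gamma\in{\rm GL}_m(\K[[\s]]).
$$
By Taylor's formula, $\f_v=Y\f(\bxi)$ for every $v\in V$.

\begin{lem}\label{lem:taylor}
There are numbers $\rho_v\ge1$, almost all equal to $1$, such that $\sum_vd_v\log\rho_v\le c\hh$ and the following hold for all $N\ge1$.
\begin{itemize}
\item[(1)] $\|[(\bzeta-\bxi)^\gamma]_N\|_v\le\rho_v^N$ for all $\gamma\in\N^n$.
\item[(2)] For every $u\in\cO_\K$, one has $\|[u]_N\|_v\le b_v\rho_v^N$, where the $b_v$ do not depend on $N$ and are almost all equal to $1$.
\item[(3)] $h([Y]_N)\le c\hh N$.
\end{itemize}
\end{lem}

\begin{proof}
We use Eisenstein's argument. Let $w$ be one of the series $\theta-\theta(x)$ and $1/q-1/q(x)$. Expanding $\chi$ or $qT-1$ at $x$, and dividing by the derivative with respect to $T$, we obtain an equation $w=\Phi(\s,w)$. The polynomial $\Phi$ contains neither the monomial $1$ nor the monomial $w$, and its coefficients are the values at $x$ of fixed elements of $\cO$.

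By induction on $|\alpha|$, the coefficient of $\s^\alpha$ in $w$ is a polynomial of degree at most $2|\alpha|-1$ in the coefficients of $\Phi$, with coefficients in $\N$ that do not depend on $x$. The value of this polynomial at $(1,\ldots,1)$ is at most $c^{|\alpha|}$, by the analytic implicit function theorem. Hence the coefficient of $\s^\alpha$ in $w$ is bounded at $v$ by $\rho_v^{|\alpha|}$, for suitable $\rho_v$ with $\sum_vd_v\log\rho_v\le c\hh$.

There are at most $(2e)^{|\alpha|}$ ways of writing $\alpha$ as an ordered sum of non-zero elements of $\N^e$. After multiplying the Archimedean $\rho_v$ by $2e$, the same bound therefore holds for all monomials in the $s_i$ and the two series $w$. This gives (2). Next, $\zeta_i-\xi_i$ is a linear combination of finitely many non-constant monomials of this kind, whose coefficients are values of fixed elements of $\cO$. Enlarging the $\rho_v$ and repeating the argument on products gives (1).

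Finally, Galochkin's condition shows that the family $(A^{[\gamma]}(\bxi))_{|\gamma|\le N}$ has height at most $c\hh N$. Only these matrices contribute to $[Y]_N$, so (3) follows from (1).
\end{proof}

\subsection{Transport of the relation}

Let $Z=(\det Y)Y^{-1}$ be the adjugate of $Y$. Write
$$
P(\X)=\sum_{|\nu|=D}\ell_\nu\X^\nu,\qquad P(Z\X)=\sum_{|\nu|=D}g_\nu\X^\nu,\qquad\psi_\mu:=\sum_{|\nu|=D}g_\nu a_{\nu\mu}\quad(\mu\in\cB).
$$
Each $\psi_\mu\in\K[[\s]]$ is a form of degree $D$ in the entries of $Z$, with coefficients in $\cO_\K$. By (B) and (C),
\begin{equation}\label{eq:transport}
\sum_{\mu\in\cB}\psi_\mu\f_v^\mu=P(Z\f_v)=(\det Y)^DP(\f(\bxi))=0\qquad(v\in V).
\end{equation}
The constant term of $\psi_\mu$ is $\sum_\nu\ell_\nu a_{\nu\mu}(x)$. If all these constant terms vanish, then (i) holds with
$$
Q:=P-\sum_{\mu\in\cB}\Big(\sum_\nu\ell_\nu a_{\nu\mu}\Big)\X^\mu.
$$
From now on, we assume that the $\psi_\mu$ are not all zero, and we prove (ii).

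Let $\F$ and $\mathbb M$ be the fields of fractions of $\cO_\K$ and $\K[[\s]]$. For $v\in V$, set $\mathbb L_v=\F(\f_v)$.

\begin{lem}\label{lem:nzd}
For every $v\in V$, the element $\Psi=\sum_\mu\psi_\mu\otimes\f_v^\mu$ is not a zero divisor in $\mathbb M\otimes_\F\mathbb L_v$.
\end{lem}

\begin{proof}
The algebraic closure $\E$ of $\F$ in $\mathbb L_v$ is a finite extension of $\F$. Hence $\mathbb M\otimes_\F\E$ is a finite product of fields $\mathbb M_i\supset\mathbb M$, and $\mathbb M\otimes_\F\mathbb L_v=\prod_i\mathbb M_i\otimes_\E\mathbb L_v$. Each factor is a domain, because $\mathbb L_v$ is a regular extension of $\E$. The image of $\Psi$ in each factor is non-zero, because the $\f_v^\mu$ are linearly independent over $\E$.
\end{proof}

The next lemma turns the single relation \eqref{eq:transport} into a system of relations of almost full rank. It does not use Condition (A).

\begin{lem}\label{lem:corank}
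Let $0<\eta<1$. There exist positive integers
$$
j\le\lceil m^4D\eta^{-2}\rceil,\qquad r\le(jD+1)^{m^2},\qquad r_0\le\eta r,
$$
and a column $\G$ of $r$ monomials of degree $j$ in the $\psi_\mu$, linearly independent over $\F$, such that
\begin{equation}\label{eq:cramer}
\Delta_v\G=\sum_{|\beta|\le Dr}\f_v^\beta\,\Gamma_\beta\,\Lambda\G\qquad(v\in V).
\end{equation}
Here, $\Delta_v\in\K_v[[\s]]$ is non-zero, $\Lambda$ is an $r_0\times r$ integer matrix, and the $\Gamma_\beta$ are $r\times r_0$ matrices over $\cO_\K$. Neither $\Lambda$ nor the $\Gamma_\beta$ depend on $v$.
\end{lem}

\begin{proof}
Let $\mathcal R_i\subset\mathbb M$ be the $\F$-vector space spanned by the monomials of degree $i$ in the $\psi_\mu$. These are forms of degree $iD$ in the entries of $Z$, so
$$
1\le\dim\mathcal R_i\le(iD+1)^{m^2}\le\exp\big(m^2\sqrt{iD}\big).
$$
For $i=\lceil m^4D\eta^{-2}\rceil$, this is less than $(1-\eta)^{-i}$. There is thus an integer $j$, $1\le j\le i$, such that $r=\dim\mathcal R_j$ and $r'=\dim\mathcal R_{j-1}$ satisfy $r'\ge(1-\eta)r$. Let $\G$ and $\G'$ be columns of monomials that form bases of these two spaces.

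Write $\psi_\mu\G'=B_\mu\G$, where $B_\mu$ is an $r'\times r$ matrix over $\F$. Let $u\in\cO_\K$ be a common denominator of the $B_\mu$, and set $B(\X)=u\sum_\mu\X^\mu B_\mu$. By \eqref{eq:transport}, we have $B(\f_v)\G=0$.

Suppose that a row $\y\in\mathbb L_v^{r'}$ satisfies $\y B(\f_v)=0$. Then $\Psi\cdot\sum_iG'_i\otimes y_i=0$ in $\mathbb M\otimes_\F\mathbb L_v$. Lemma \ref{lem:nzd} and the independence of the $G'_i$ give $\y=0$. Hence $B(\f_v)$ has rank $r'$. As $\G\ne0$, the integer $r_0:=r-r'$ is positive.

Since $V$ is finite, we can choose $\Lambda$ so that the square matrices $\binom{B(\f_v)}{\Lambda}$, $v\in V$, all have non-zero determinant $\Delta_v$. Cramer's rule gives \eqref{eq:cramer}, where $\sum_\beta\X^\beta\Gamma_\beta$ consists of the last $r_0$ columns of the adjugate of $\binom{B(\X)}{\Lambda}$.
\end{proof}

The coordinates of $\G$ are polynomials of degree at most $mjD$ in the entries of $Y$, with coefficients in $\cO_\K$. By Lemma \ref{lem:taylor},
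\begin{equation}\label{eq:heightG}
h([\G]_N)\le c\,jD\,\hh N+O(1).
\end{equation}

\subsection{Auxiliary function}

Set $\kappa=\lceil2/\delta\rceil$ and $M=\kappa L$, where $L$ is a large integer.

In the basis $1,\theta,\ldots,\theta^{b-1}$, multiplication by $\zeta_i$ is given by a matrix $q^{-a}S_i$, where $a\in\N$ and $S_i$ has entries in $\K_0[\bt]$. If $F=\sum_\gamma F_\gamma\z^\gamma\in\K_0[\z]$ has degree at most $M$, multiplication by $q^{aM}F(\bzeta)$ is therefore given by
$$
\sum_\gamma F_\gamma\,q^{a(M-|\gamma|)}S_1^{\gamma_1}\cdots S_n^{\gamma_n}.
$$
This polynomial matrix has degree at most $c_1M$ and height at most $h(F)+c_1M$. We apply Lemma \ref{lem:corank} with
$$
\eta:=\big(2b\,e!\,(c_1\kappa+2)^e\big)^{-1}.
$$
Then $1/\eta$, $j$ and $r$ are at most $C$.

\begin{lem}\label{lem:siegel}
For every large $L$, there is a non-zero row $\p\in\K[\bt]^r$, of degree at most $L$ and height at most $CL$, such that
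\begin{equation}\label{eq:aux}
\p\sum_\beta[\f^\beta]_M(\bzeta)\,\Gamma_\beta=0\quad\text{in }\cO_\K^{r_0}.
\end{equation}
\end{lem}

\begin{proof}
The family of polynomials $[\f^\beta]_M$ has height at most $cDrM+O(\log M)$. Multiply \eqref{eq:aux} by $q^{aM}$ and by a power of $q$ that clears the denominators of the $\Gamma_\beta$. Expanding in the powers of $\theta$, we get $br_0$ polynomial identities of degree at most $c_1M+L+O(1)$. They amount to at most $br_0(c_1\kappa+2)^eL^e$ linear equations over $\K$, whose coefficients form a family of height at most $CL$.

The number of unknowns is at least $rL^e/e!$, which is at least twice the number of equations. By Siegel's lemma over $\K$ \cite[Section 2.9]{BG}, there is a non-zero solution of projective height at most $CL+O(\log L)$. We scale it so that one of its coefficients is $1$.
\end{proof}

Our auxiliary function is $E:=\p\G\in\K[[\s]]$. It is non-zero, since the coordinates of $\G$ are linearly independent over $\F$. Let $\tau$ be its order at $\s=0$.

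\subsection{Lower bound for the order of $E$}\label{sub:order}

\begin{lem}\label{lem:order}
There is $C_1\ge1$ such that, if $h(\bt(x))\ge2C_1+1$, then $\tau\ge L/(3C_1)$ for all large $L$.
\end{lem}

\begin{proof}
We may assume that $\tau\le L$. Fix a monomial order that refines the total degree. Let $E_\alpha\s^\alpha$ be the lowest term of $E$, and let $\s^{\alpha_v}$ be the lowest monomial of $\Delta_v$. Set $N=\tau+1+\max_{v\in V}|\alpha_v|$, so that $N=\tau+O(1)$. The polynomial $\tilde\p(\s)=\p(\bt(x)+\s)$ satisfies
\begin{equation}\label{eq:ptilde}
h(\tilde\p)\le L\,h(\bt(x))+CL.
\end{equation}
At every place $v$, we have
\begin{equation}\label{eq:trivial}
\log|E_\alpha|_v\le\log\|\tilde\p\|_v+\log\|[\G]_N\|_v+O(\log L),
\end{equation}
where the last term is absent if $v$ is finite.

Set $\epsilon_v=2$ if $v$ is Archimedean, and $\epsilon_v=1$ otherwise. We claim that, for $v\in V$,
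\begin{equation}\label{eq:gain}
\log|E_\alpha|_v\le\log\|\tilde\p\|_v+\log\|[\G]_N\|_v+N\log\frac{\rho_v^2}{\|\bxi\|_v}-M\log\frac{R_v}{\epsilon_v\|\bxi\|_v}+o(L).
\end{equation}
If $\epsilon_v\|\bxi\|_v\ge R_v$, this follows from \eqref{eq:trivial}. Otherwise, write $\f^\beta=\sum_\nu F_\nu\z^\nu$ and set $T_\beta=\f^\beta-[\f^\beta]_M$. The coefficient of $(\z-\bxi)^\gamma$ in the $v$-adic Taylor series of $T_\beta$ satisfies
$$
\Big|\sum_{|\nu|>M}F_\nu\binom\nu\gamma\bxi^{\nu-\gamma}\Big|_v\le\|\bxi\|_v^{-|\gamma|}\Big(\frac{\epsilon_v\|\bxi\|_v}{R_v}\Big)^M\exp(o(L)),
$$
uniformly in $\gamma$, because $|F_\nu|_v\le R_v^{-|\nu|}\exp(o(|\nu|))$ and $|\binom\nu\gamma|_v\le\epsilon_v^{|\nu|}$. Let $T_{\beta,v}\in\K_v[[\s]]$ be the result of substituting $\bzeta$ into this Taylor series. By Lemma \ref{lem:taylor}(1),
$$
\|[T_{\beta,v}]_N\|_v\le\Big(\frac{\rho_v}{\|\bxi\|_v}\Big)^N\Big(\frac{\epsilon_v\|\bxi\|_v}{R_v}\Big)^M\exp(o(L)).
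$$
On the other hand, \eqref{eq:cramer} and \eqref{eq:aux} give
\begin{equation}\label{eq:tail}
\Delta_vE=\sum_\beta T_{\beta,v}\,\p\,\Gamma_\beta\Lambda\G.
\end{equation}
The coefficient of $\s^{\alpha+\alpha_v}$ on the left is $E_\alpha$ times a non-zero element of $\K_v$ that does not depend on $L$. Bounding the same coefficient on the right, with Lemma \ref{lem:taylor}(2) applied to the entries of the $\Gamma_\beta$, we obtain \eqref{eq:gain}.

Since $\bxi\ne0$, we have $\sum_{v\in V}d_v\log(1/\|\bxi\|_v)\le h(\bxi)\le c\hh$. The product formula for $E_\alpha\in\K^\star$, together with \eqref{eq:heightG} and \eqref{eq:ptilde}--\eqref{eq:gain}, now gives
$$
M(\lambda_V(\bxi)-\log2)\le L\,h(\bt(x))+CL+C\hh\tau+o(L).
$$
By (A), $M\lambda_V(\bxi)\ge2L\,h(\bt(x))$. Hence
$$
L\big(h(\bt(x))-C_1\big)\le C_1\hh\tau+o(L)
$$
for a suitable $C_1\ge1$. If $h(\bt(x))\ge2C_1+1$, the left-hand side is at least $L\hh/2$, and the lemma follows.
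\end{proof}

\subsection{End of the proof}

It remains to pass from the series $E$ to a polynomial. The following lemma is a variant of Shidlovskii's determinant construction.

\begin{lem}\label{lem:det}
Consider an integrable system of size $w$ in the variables $\bt$, with coefficients in $\K[\bt,1/q]$, and a solution $\U\in\K[[\s]]^w$. Let $\bP\in\K[\bt]^w$ be a row such that $\bP\U\ne0$. Then the ideal of $\K[[\s]]$ generated by the derivatives of $\bP\U$ of order less than $w$ contains a non-zero polynomial $\Theta\in\K[\bt]$ such that
$$
\deg\Theta\le w\deg\bP+O(1),\qquad h(\Theta)\le w\,h(\bP)+O(\log(2+\deg\bP)).
$$
The first bound also holds for each partial degree. The implied constants do not depend on $\bP$.
\end{lem}

\begin{proof}
The system provides rows $\bP_\alpha$ over $\K[\bt,1/q]$ such that $\partial^\alpha(\bP\y)=\bP_\alpha\y$ for every solution $\y$. The $\K(\bt)$-spaces spanned by the $\bP_\alpha$ with $|\alpha|\le i$ increase strictly with $i$ until they become stationary. The span of all the $\bP_\alpha$ thus has a basis made of rows with $|\alpha|<w$. Let $\Pi$ be the $w'\times w$ matrix formed by these rows.

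A non-zero solution does not vanish at $\s=0$. By integrability, $\U$ is then the first column of a matrix of solutions $\mathcal Y\in{\rm GL}_w(\K[[\s]])$. The matrix $S=\Pi\mathcal Y$ has rank $w'$ and satisfies $\partial S/\partial t_i=J_iS$, for some matrices $J_i$ over $\K(\bt)$. Its first column consists of derivatives of $\bP\U$. This column is non-zero, because $\bP$ lies in the row space of $\Pi$.

Let $S_0$ be a non-singular $w'\times w'$ submatrix of $S$ that contains the first column. All derivatives of $S_0^{-1}S$ vanish, so this matrix has entries in $\K$. From $\Pi=S_0(S_0^{-1}S)\mathcal Y^{-1}$, we see that every maximal minor of $\Pi$ is a multiple of $\det S_0$ in $\K[[\s]]$. Expanding $\det S_0$ along the first column, we conclude that these minors lie in the required ideal. We take for $\Theta$ a non-zero maximal minor, multiplied by a fixed power of $q$. The bounds follow, since each $\bP_\alpha$ with $|\alpha|<w$ is the image of $\bP$ under a fixed differential operator.
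\end{proof}

Set $A'_i=\sum_k(\partial\zeta_k/\partial t_i)A_k(\bzeta)$. Then $\partial Y/\partial t_i=A'_iY$, and so
$$
\partial Z/\partial t_i=(\tr A'_i)Z-ZA'_i.
$$
These formulas define an integrable connection on the module of forms of degree $jD$ in $m^2$ indeterminates with coefficients in $\cO$. This module is free over $\K_0[\bt,1/q]$, of rank $w\le b(jD+1)^{m^2}\le C$. Let $\U$ be the column of all products of a power $\theta^i$, $0\le i<b$, by a monomial of degree $jD$ in the entries of $Z$. It is a solution of the corresponding integrable system of size $w$.

The coordinates of $\G$ are linear combinations of those of $\U$ over $\K[\bt,1/q]$. Hence, for a fixed integer $a'$, we have $q^{a'}E=\bP\U$, where $\bP\in\K[\bt]^w$ has degree at most $L+O(1)$ and height at most $h(\p)+O(1)$.

If $h(\bt(x))<2C_1+1$, we already know that (ii) holds. Otherwise, Lemmas \ref{lem:order} and \ref{lem:det} provide, for large $L$, a non-zero polynomial $\Theta$ such that
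$$
\size(\Theta)\le CL\qquad\text{and}\qquad\ord_{\bt(x)}\Theta\ge\tau-w\ge\frac{L}{4C_1}.
$$
Theorem \ref{thm:vanishing} now gives (ii). This proves Theorem \ref{thm:chart}.\qed

\section{Proofs of the main results}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:global}}

The homogeneous relations satisfied by $\f$ generate an ideal of $\K_0(\z)[\X]$. Choose a finite Gr\"obner basis of this ideal made of monic forms. Let $q$ be a multiple of $q_0$ and of the denominators of their coefficients. We use the chart $\cO=\K_0[\z,1/q]$, with $\bt=\bzeta=\z$. It does not depend on $D$. If $q(\bxi)=0$ or if $V$ is empty, then (ii) holds, so we assume otherwise.

Let $\cB$ be the set of exponents of the standard monomials of degree $D$. Division by the Gr\"obner basis expresses each $\f^\nu$, $|\nu|=D$, as a combination over $\cO$ of the $\f^\mu$, $\mu\in\cB$. The latter are linearly independent over $\K_0(\z)$, and hence over $\Qb(\z)$, as their coefficients lie in $\K_0$. By the assumption on $\Qb(\z,\f)$, they are strongly independent. Taylor expansion at $\bxi$ is injective on the series that converge for $\|\z\|_v<R_v$, so Condition (C) holds.

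We apply Theorem \ref{thm:chart}. In case (i), we multiply $Q$ by a power of $q/q(\bxi)$. In case (ii), we scale the polynomial so that one of its coefficients is $1$.\qed

\subsection{Proof of Theorem \ref{thm:lifting}}

We may assume that $\delta\le1$. Fix $R\in(0,1]$ such that $\f$ converges on the complex polydisc $\mathbb D=\{\|\z\|<R\}$. Let $\mathcal S$ be the set of pairs $(\bxi,P)$ as in the statement, with \eqref{eq:small} replaced by the conditions $\bxi\in\mathbb D$ and $0<\|\bxi\|\le H(\bxi)^{-\delta}$.

\smallskip\noindent\emph{Claim. Every irreducible subvariety $W\subset\mathbb A^n$ over $\Qb$ has a proper closed subset $W'$ over $\Qb$ such that, for all $(\bxi,P)\in\mathcal S$ with $\bxi\in W\setminus W'$, the form $P$ lifts along $W$ at $\bxi$.}
\smallskip

The theorem follows from the claim. Indeed, we apply it to $\mathbb A^n$, then to the components of the resulting closed set, and so on. This produces finitely many varieties. We then choose $\varepsilon<R$ so small that those which miss the origin also miss the polydisc $\|\z\|\le\varepsilon$.

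Let us prove the claim. It is trivial if $W$ is a point or if $q_0$ vanishes on $W$. Otherwise, choose coordinates $\bt$ among $\z$ that form a transcendence basis of $\Qb(W)$. Let $W^\circ$ be a smooth dense Zariski open subset of $W$ on which $\bt$ is \'etale. The semi-algebraic set $W^\circ(\C)\cap\mathbb D$ has finitely many connected components, so it is enough to consider the points $\bxi$ of one component $\Omega$.

The field $\mathbb L=\Qb(W)(\f)$ consists of meromorphic functions on $\Omega$. The algebraic closure $\E$ of $\Qb(\bt)$ in $\mathbb L$ is a finite extension $\Qb(\bt)(\theta)$. We take $\theta$ integral over $\Qb[\bt]$, so that it is holomorphic on $\Omega$, and we let $\chi$ be its minimal polynomial. Let $(\f^\mu)_{\mu\in\cB}$ be a basis over $\E$ of the span of the monomials of degree $D$ in $\f$, and write $\f^\nu=\sum_\mu a_{\nu\mu}\f^\mu$. This basis is strongly independent. After enlarging $\K_0$ and choosing $q$ suitably, we obtain a chart $\cO=\K_0[\bt,1/q][\theta]$ that contains the $a_{\nu\mu}$, with $\bzeta$ the restriction of $\z$ to $W$.

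Let $(\bxi,P)\in\mathcal S$, with $\bxi\in\Omega$ and $q(\bt(\bxi))\ne0$. Evaluation at $\bxi$ is a $\K'$-point $x$ of the chart, where $\K'=\K\K_0(\theta(\bxi))$ has degree at most $d':=db[\K_0:\Q]$. Let $v$ be the place given by $\K'\subset\C$, and set $V=\{v\}$. Taylor expansion at $\bxi$ in the local coordinates $\bt$ is injective on $\mathbb L$, so Conditions (B) and (C) hold. By Northcott's theorem, apart from finitely many $\bxi$,
$$
\lambda_V(\bxi)\ge\frac{\delta h(\bxi)+\log R}{d'}\ge\frac{\delta}{2d'}\,h(\bt(x)).
$$
Theorem \ref{thm:chart} thus applies. In case (i), $P$ lifts along $W$ at $\bxi$. In case (ii), $\bt(\bxi)$ is a zero of a non-zero polynomial of bounded size, with coefficients in a field of degree at most $d'$. Up to scalars, there are only finitely many such polynomials, and none of them vanishes on $W$. This proves the claim.\qed

\begin{proof}[Proof of Corollary \ref{cor:generic}]
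Apply Theorem \ref{thm:lifting} to $(1,\f)$. The monomials of degree $D$ in $1,f_1,\ldots,f_p$ are strongly independent. Complete them to a maximal strongly independent family $\cB$ of monomials of degree $D$ in $(1,\f)$. The other monomials are combinations of these, with coefficients $a_{\nu\mu}$ that are algebraic and meromorphic on $\mathbb D$. Choose a hypersurface that contains the poles of the $a_{\nu\mu}$ and all the $W_i\ne\mathbb A^n$.

Outside this hypersurface, a relation $P$ supported on $\cB$ has a lift $Q$ along $\mathbb A^n$. Necessarily $Q=\sum_{\nu\notin\cB}b_\nu(\X^\nu-\sum_\mu a_{\nu\mu}\X^\mu)$, where $b_\nu$ is the coefficient of $\X^\nu$ in $Q$. Since $b_\nu(\bxi)=0$ for $\nu\notin\cB$, we get $P=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:separated}}

We use the construction of Section \ref{sec:proof} with a different degree in each variable. Theorem \ref{thm:vanishing} is replaced by Roth's lemma, in the form given in \cite[Lemma 6.3.7]{BG}.

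\begin{lem}\label{lem:roth}
Let $\Theta\in\Qb[\z]$ be non-zero, of degree at most $D_i$ in $z_i$, where $D_i\ge1$. Let $\bxi\in\Qb^n$ and $0<\sigma\le1/2$. Assume that $D_{i+1}\le\sigma D_i$ for $i<n$, and that $\sigma D_ih(\xi_i)\ge h(\Theta)+4nD_1$ for $i\le n$. Then $\partial^\alpha\Theta(\bxi)\ne0$ for some $\alpha$ such that $\sum_i\alpha_i/D_i\le2n\sigma^{1/2^{n-1}}$.
\end{lem}

Set $\f=\f_1(z_1)\otimes\cdots\otimes\f_n(z_n)$. Its coordinates are strongly independent. Indeed, consider a relation between them whose coefficients are algebraic functions, holomorphic on a small polydisc. Fixing $z_1,\ldots,z_{n-1}$ shows that the coefficient of each $f_{n,j}(z_n)$ vanishes, and one concludes by induction.

We may assume that $\K\supset\K_0$, after increasing $d$. From now on, $c,c_2,c_3$ denote positive numbers that depend only on the $\f_i$, their systems, $d$, and $\delta$. Set $\omega_i=h(\xi_i)$, and let $v$ be the place given by $\K\subset\C$. Fix $R\in(0,1]$ such that $\f$ converges absolutely for $\|\z\|\le R$. If $C_0$ is large, then $\bxi$ is regular and, by Liouville's inequality,
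\begin{equation}\label{eq:xi}
\exp(-d\omega_i)\le|\xi_i|\le\frac R2\exp(-\delta\omega_i/2).
\end{equation}

Assume that a non-zero linear form over $\K$ vanishes at $\f(\bxi)$. Set
$$
\kappa=\lceil2d(n+2)/\delta\rceil,\qquad\eta=\tfrac12(\kappa+2)^{-n}.
$$
We apply Lemma \ref{lem:corank} with $\cO=\K_0[\z,1/q_0]$, $\bt=\bzeta=\z$, $V=\{v\}$, $D=1$, and $(a_{\nu\mu})$ the identity matrix. Multiplying \eqref{eq:cramer} by a power of $q_0$, we may assume that the $\Gamma_\beta$ have polynomial entries.

\smallskip\noindent\emph{Auxiliary function.}
Set $L_i=\lfloor L/\omega_i\rfloor$. Let $F_\beta$ be the part of $\f^\beta$ of degree at most $\kappa L_i$ in each $z_i$. The $F_\beta$ form a family of height at most $cL/\omega_1$. We look for a row $\p\in\K[\z]^r$, of degree at most $L_i$ in $z_i$, such that $\p\sum_\beta F_\beta\Gamma_\beta=0$. For large $L$, there are at most $r_0(\kappa+2)^nL_1\cdots L_n$ equations and at least twice as many unknowns. Siegel's lemma gives a non-zero solution with $h(\p)\le cL/\omega_1$. If $C_0$ is large, then $\tilde\p(\s)=\p(\bxi+\s)$ has height at most $(n+1)L$.

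\smallskip\noindent\emph{Order of vanishing.}
Give $\s^\alpha$ the weight $\sum_i\omega_i\alpha_i$, and fix a monomial order that refines the weight. Let $\tau$ be the weight of the lowest term of $E=\p\G$. Suppose that $\tau\le L$, and let $N=\tau+O(1)$ be the weight of the lowest term of $\Delta_vE$.

We have $Y=Y_1(s_1)\otimes\cdots\otimes Y_n(s_n)$, where $Y_i$ is the corresponding matrix for $\f_i$. A monomial of weight at most $N$ has degree at most $N/\omega_i$ in $s_i$. By Lemma \ref{lem:taylor}(3), applied to each $Y_i$, the coefficients of $\G$ of weight at most $N$ therefore form a family of height at most $cN+O(\log L)$.

Each monomial of $T_\beta=\f^\beta-F_\beta$ has degree greater than $\kappa L_i$ in some $z_i$. By \eqref{eq:xi}, the Taylor coefficient of $T_\beta$ at $\bxi$ of index $\alpha$, when $\alpha$ has weight at most $N$, is
$$
O\Big(\prod_i|\xi_i|^{-\alpha_i}\max_i\big(2|\xi_i|/R\big)^{\kappa L_i}\Big)=O\big(\exp(dN-\delta\kappa L/2)\big).
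$$
Identity \eqref{eq:tail} still holds. As in Section \ref{sub:order}, we use it to bound the lowest coefficient of $E$ at $v$, and we use the trivial bound at the other places. Since $d_v\ge1/d$, the product formula gives
$$
(n+2)L\le\frac{\delta\kappa L}{2d}\le(n+1)L+c\tau+O(\log L).
$$
Hence $\tau\ge L/c_2$ for large $L$, in all cases.

\smallskip\noindent\emph{Contradiction.}
Lemma \ref{lem:det}, applied as at the end of Section \ref{sec:proof}, gives a non-zero $\Theta\in\K[\z]$ of height at most $cL/\omega_1$ and of degree at most $D_i:=\lceil2wL/\omega_i\rceil$ in $z_i$, where $w\le c$. Every monomial of $\Theta(\bxi+\s)$ has weight at least $\tau-O(1)$. For large $L$, it follows that $\partial^\alpha\Theta(\bxi)=0$ whenever $\sum_i\alpha_i/D_i\le1/c_3$.

Choose $\sigma\in(0,1/2]$ such that $2n\sigma^{1/2^{n-1}}\le1/c_3$. For large $L$, we have
$$
D_{i+1}\le\frac{2D_i}{C_0},\qquad D_i\omega_i\ge L,\qquad h(\Theta)+4nD_1\le\frac{cL}{C_0}.
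$$
As $c$ and $\sigma$ do not depend on $C_0$, this contradicts Lemma \ref{lem:roth} when $C_0$ is large enough.\qed

\subsection{Proof of Corollary \ref{cor:polylog}}

\begin{lem}\label{lem:polylog}
Let $W\subset\mathbb A^n$ be an irreducible variety that contains the origin. Let $\bxi$ be a smooth point of $W$ such that $0<|\xi_i|<1$ for all $i$ and the numbers $1-\xi_i$ are multiplicatively independent. Then the germs at $\bxi$ of $1$ and of the $\Li_j(z_i)$, $j\ge1$, restricted to $W$, are linearly independent over the algebraic closure of $\C(W)$.
\end{lem}

\begin{proof}
If $u_1,\ldots,u_p\in\C(W)^\star$ are multiplicatively independent modulo constants, then no non-trivial $\C$-linear combination of the $du_i/u_i$ is the differential of an algebraic function. This is seen by taking residues on a smooth projective model of a finite extension of $\C(W)$. Comparing the values at the origin and at $\bxi$, we see that this remark applies to each single function $z_i$, and to the family $1-z_1,\ldots,1-z_n$.

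Suppose that there is a non-trivial relation $a_0+\sum_{i,j}a_{ij}\Li_j(z_i)=0$. Choose one in which the largest index $j=J$ is minimal, and then the number of terms of index $J$ is minimal. Normalize it so that some $a_{iJ}$ is $1$. By minimality, the relations obtained by differentiating it are trivial. Thus the $a_{iJ}$ are constant, and
$$
da_{i,J-1}=-a_{iJ}\frac{dz_i}{z_i}\quad\text{if }J\ge2,\qquad\qquad da_0=\sum_ia_{i1}\frac{d(1-z_i)}{1-z_i}\quad\text{if }J=1.
$$
Both cases are impossible.
\end{proof}

The case $n=1$ of the lemma and the theorem of \cite{CC} show that $(1,\Li_1,\ldots,\Li_k)$ is a $G$-vector, with $q_0=z(1-z)$, and that it satisfies the assumption of Theorem \ref{thm:separated}.

To prove (i), apply Theorem \ref{thm:lifting}, with $D=1$, to the concatenation of $n$ copies of this vector in the variables $z_1,\ldots,z_n$. A non-trivial linear relation between the numbers in (i) would lift along some $W_i$, which contradicts Lemma \ref{lem:polylog}.

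To prove (ii), let $C_0$ be given by Theorem \ref{thm:separated} for two copies of this vector, with $d=\delta=1$. If $b\ge a^{C_0}$ and $a$ is large, that theorem gives the result. Otherwise, $\bxi=(1/a,1/b)$ satisfies $H(\bxi)\le a^{1+C_0}$, and hence \eqref{eq:small} with $\delta=1/(1+C_0)$. The numbers $1-1/a$ and $1-1/b$ are distinct elements of $(0,1)$, and neither is a proper power in $\Q$. They are thus multiplicatively independent, and (i) applies.\qed

\end{document}
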